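\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage[linktocpage=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Res}{Res}

\begin{document}
\setcounter{tocdepth}{1}

\title[Siegel renormalization beyond periodic type]{Hyperbolicity and universality of Siegel renormalization beyond periodic type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
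We prove that the renormalization horseshoe for Siegel disks of any bounded type is uniformly hyperbolic, with a one-dimensional unstable direction. The rate of contraction does not depend on the bound, and the proof uses no computer.

The main step is a theorem valid for every irrational $\theta$, with constants independent of $\theta$. The postcritical set of $e^{2\pi i\theta}z+z^2$ survives every small holomorphic perturbation near the Mother Hedgehog which preserves the multiplier, and the conjugacy is $C^{1+\alpha}$-conformal at the critical point.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider the quadratic polynomial
$$P_\theta(z)=e^{2\pi i\theta}z+z^2,\qquad\theta\in(0,1)\setminus\mathbb Q.$$
When $\theta$ is of bounded type, it has a Siegel disk bounded by a quasicircle through the critical point. For the golden mean, Widom \cite{Wi} explained the universal self-similarity of this curve by a conjectural hyperbolic fixed point of renormalization. MacKay and Percival \cite{MP} proposed that the other rotation numbers are governed by a hyperbolic horseshoe.

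The fixed point was constructed by Stirnemann \cite{St}, and the horseshoe of bounded type comes from the work of McMullen \cite{McM}. Hyperbolicity was first obtained for rotation numbers of high type, through the theory of Inou and Shishikura \cite{IS,Ya}. Gaidashev and Yampolsky \cite{GY} then settled the golden-mean case by a computer-assisted proof in a space of almost commuting pairs. Dudko, Lyubich and Selinger \cite{DLS} proved that every periodic point of pacman renormalization is hyperbolic, and Lim \cite{Lim} carried this over to critical quasicircle maps. These theorems concern one periodic orbit at a time, and do not give hyperbolicity of the horseshoe; see the survey \cite[\S3.7]{Du}.

For arbitrary $\theta$, uniform {\it a priori} bounds are due to Dudko and Lyubich \cite{DL}. Dudko, Lim and Lyubich \cite{DLL} have recently shown that the full attractor of renormalization of the polynomials $P_\theta$ is rigid. Their theorem gives universality without a rate of convergence, and they announce a proof of hyperbolicity as future work.

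We prove two results. The first is the conjecture of MacKay and Percival for all bounded types, in the setting of \cite{GY}: the whole horseshoe is uniformly hyperbolic with one unstable direction, and the stable rate is independent of the bound.

The second has no arithmetic hypothesis, and covers Cremer points as well. Let $g$ be a holomorphic perturbation of $P_\theta$ with the same multiplier, defined only near the hull of the postcritical set. Then the postcritical set of $g$ is a quasiconformal copy of that of $P_\theta$, and the two sets approach each other exponentially fast under rescaling at the critical point. Neither the permitted size of the perturbation nor the rate depends on $\theta$. Stability of this kind was known for periodic type \cite{GY,DLS}.

The second result is what the hyperbolicity conjecture for the full attractor \cite[Conjecture 3.5]{Du} predicts for the stable manifold of $P_\theta$. We do not prove that conjecture: for unbounded type we construct no operator on a Banach neighborhood of the attractor. We also leave aside the two-dimensional maps considered in \cite{GY}.

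The proof estimates the adjoint of the linearized renormalization. Its starting point is the principle of Thurston and Epstein \cite{Ep} that push-forward loses mass of a quadratic differential. We show that a definite fraction is lost on every scale, uniformly in $\theta$. We borrow the almost Schwarz lemma from de Faria and de Melo \cite{dFdM}, and the contraction of the commutator from \cite{GY}. The quasiconformal symmetry in Lemma~\ref{lem:euclid} is modeled on a reflection used in \cite{BT}.

\subsection*{Structure of the paper}
The definitions and the two main theorems are in \S\ref{sec:def}. In \S\ref{sec:geom} we quote the {\it a priori} bounds and draw their geometric consequences. The principal estimate is proved in \S\ref{sec:qd}. We integrate it in \S\ref{sec:univ} to obtain universality for all rotation numbers, and deduce hyperbolicity in \S\ref{sec:hyp}.

\section{Almost commuting pairs and the renormalization horseshoe}\label{sec:def}

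Let $\theta=[a_1,a_2,\dots]$ have convergents $p_n/q_n$, with $q_0=1$, and put $\ell_n=|q_n\theta-p_n|$. We write $c=c_0$ for the critical point of $P=P_\theta$, and $c_i=P^i(c)$. Thus $P(z)-c_1=(z-c)^2$ and $|c_1|=1/4$. The Siegel disk, when it exists, is $Z=Z_\theta$.

\subsection{The horseshoe}
Fix $A\ge1$ and suppose that all $a_i\le A$. Let $\zeta^\theta_n=(\eta,\xi)$ be the pair $(P^{q_{n+1}},P^{q_n})$, written in the affine coordinate in which $c=0$ and $c_{q_n}=1$. The maps $\eta$ and $\xi$ act on the arcs $I=[0,\xi(0)]$ and $J=[0,\eta(0)]$ of $\partial Z$, respectively. We have $\zeta_{n+1}^\theta=\cR\zeta^\theta_n$, where $\cR(\eta,\xi)$ is the linear rescaling of $(\eta^a\circ\xi,\eta)$ and $a=a_{n+2}$.

We use the following facts from McMullen's theory \cite{McM}; see also \cite[\S4]{AL} and \cite{Ya}. The constants depend on $A$.

\begin{itemize}
\item[(H1)] For some $r>0$ and all large $n$, the maps $\eta,\xi$ are uniformly bounded in the $r$-neighborhoods of $I,J$, where $0$ is their only critical point. The limits of $\zeta_n^\theta$, as $n\to\infty$ through even values and $\theta$ varies, form a compact set $\Lambda_A$. On it, $\cR^2$ is conjugate to the square of the shift on $\{1,\dots,A\}^{\mathbb Z}$.
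\item[(H2)] For every $\zeta\in\Lambda_A$ there is $\theta$ such that the distance between $\cR^n\zeta$ and $\zeta_n^\theta$ tends to zero exponentially.
\item[(H3)] Given $r'>0$, for all large $k$ the compositions which define $\cR^k\zeta$ in the $r$-neighborhoods of its arcs use $\eta,\xi$ only in the $r'$-neighborhoods of $I,J$.
\end{itemize}

The rescaled Siegel disks are uniform quasidisks. So the arcs of $\zeta\in\Lambda_A$ lie on the boundary of a limiting domain, which has a conformal map $t$ onto a half-plane with
$$t(0)=0,\qquad t\circ\xi=t+1,\qquad t\circ\eta=t-\beta(\zeta).$$
Here $\beta(\zeta)\in(0,1)$ is the rotation number. The arcs and $t$ depend continuously on $\zeta$.

Following \cite{St,GY}, call a pair of holomorphic maps {\it almost commuting} if
$$\eta'(0)=\xi'(0)=0,\qquad\xi(0)=1,\qquad\eta\circ\xi-\xi\circ\eta=O(z^3).$$
Divide $\Lambda_A$ into finitely many small clopen pieces. For each piece choose Jordan neighborhoods of the arcs $I$ and $J$, lying in their $r/2$-neighborhoods. The almost commuting pairs on these domains, continuous up to the boundary, form a Banach manifold near the piece. Let $\cB$ be the disjoint union of these manifolds. By (H3), for large even $k$ the operator $\cR^k$ is analytic and compact from a neighborhood of $\Lambda_A$ in $\cB$ to $\cB$. Fix any such $k$.

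\subsection{Statement of results}

\begin{thm}\label{thm:hyp}
There is an absolute constant $\lambda<1$ such that, for every $A$, the set $\Lambda_A$ is uniformly hyperbolic for $\cR^k$ in the following sense. There is a continuous invariant splitting $T_\zeta\cB=E^s_\zeta\oplus E^u_\zeta$ over $\Lambda_A$, with $\dim_\CC E^u_\zeta=1$, such that for all positive multiples $n$ of $k$
$$\|D\cR^n|_{E^s_\zeta}\|\le C\lambda^n,\qquad
\|D\cR^n|_{E^u_\zeta}\|\asymp\prod_{i=0}^{n-1}\beta(\cR^i\zeta)^{-2}.$$
The multiplicative constants depend on $A$, $\cB$ and $k$.
\end{thm}

For $A=1$ this is the one-dimensional hyperbolicity theorem of \cite{GY}, up to the choice of the domains and of the iterate.

For irrational $\theta$ let $H_\theta$ be the {\it Mother Hedgehog} of $P_\theta$ (see \cite{DL} and \cite[\S4]{DLL}). It is a full continuum which contains $0$ and the critical orbit. It equals $\overline{Z_\theta}$ for $\theta$ of bounded type, and depends continuously on the irrational $\theta$. Let $G$ be its Green function with pole at infinity, extended by zero on $H_\theta$, and set
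$$U_\delta=U_\delta(\theta)=\{G<\delta\}.$$

\begin{thm}\label{thm:univ}
There is an absolute constant $\alpha>0$, and for every $\delta>0$ there are $\eps_0,C>0$, with the following property. Let $\theta$ be any irrational number, and let $g$ be holomorphic in $U_\delta(\theta)$ with
$$g(0)=0,\qquad g'(0)=e^{2\pi i\theta},\qquad\eps=\sup|g-P_\theta|\le\eps_0.$$
Then $g$ has a unique critical point $c(g)$ in $U_{\delta/2}$, and its orbit $c_i(g)$ stays in $U_\delta$. There is an $e^{C\eps}$-quasiconformal homeomorphism $h$ of $\CC$ with $h(c_i)=c_i(g)$ for all $i\ge0$. Moreover, for some $a$ with $|a-1|\le C\eps$,
$$|h(z)-h(c)-a(z-c)|\le C\eps|z-c|^{1+\alpha}$$
on the postcritical set of $P_\theta$.
\end{thm}

\begin{cor}\label{cor:scaling}
Under the same hypotheses, with an absolute $\lambda<1$,
$$\left|\frac{c_{q_{n+1}}(g)-c(g)}{c_{q_n}(g)-c(g)}-\frac{c_{q_{n+1}}-c}{c_{q_n}-c}\right|\le C(\delta)\,\eps\lambda^n.$$
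\end{cor}

\section{Uniform geometry of Siegel disks}\label{sec:geom}

In \S\S\ref{sec:geom}--\ref{sec:qd} the number $\theta$ is {\it noble}, that is, $a_i=1$ for large $i$. After complex conjugation we may assume $\theta<1/2$. Noble numbers are dense, and all our estimates will be uniform in $\theta$. In \S\S\ref{sec:geom}--\ref{sec:univ}, the constants $C>0$ and $\lambda\in(0,1)$, and those implied by $\asymp$, are absolute unless a dependence is shown. They may change from line to line.

\subsection{A priori bounds}
Put $\Omega=\CC\setminus\overline Z$. Let $\Phi:\CC\setminus\overline{\mathbb D}\to\Omega$ be a Riemann map, and let $\Pi(w)=\Phi(e^{-2\pi iw})$ be the covering of $\Omega$ by the upper half-plane $\HH$. We use the same names for objects in $\overline\Omega$ and for their lifts to $\overline\HH$. An arc $T\subset\partial Z$ has a {\it length} $|T|$, measured in $\RR$, and an {\it angular length}, measured in the linearizing coordinate of $Z$.

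For $n\ge-1$, let $\cG_n$ be the partition of $\partial Z$ by the preimages $c_{-i}\in\partial Z$ of $c$ with $0\le i<q_{n+1}$. Its {\it tiles} have angular length between $\ell_n$ and $\ell_n+\ell_{n+1}$, where $\ell_{-1}=1$. Each tile is properly subdivided within two generations. Call a point {\it exposed} if, for every $n$, it is within angular distance $2\ell_{n+1}$ of a vertex of $\cG_n$. Since $c_i$ and $c_{i-q_{n+1}}$ are at angular distance $\ell_{n+1}$, the points $c$, $c_1$, $c_{q_m}$ and $c_{1\pm q_m}$ are exposed.

We quote the bounds of Dudko and Lyubich \cite{DL}, in the form given by Dudko and Lim \cite{DLim} and collected in \cite[\S2.2, Proposition 2.5, Lemma 2.7]{BT}.

\begin{thm}\label{thm:bounds}
The following hold uniformly in $n$ and in noble $\theta$.
\begin{itemize}
\item[(B1)] Adjacent tiles of $\cG_n$ have comparable lengths. An arc of angular length between $\ell_n$ and $\ell_n+\ell_{n+1}$ is comparable to each tile of $\cG_n$ which it meets.
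\item[(B2)] If $T_1,\dots,T_N$ are the consecutive tiles of $\cG_{n+1}$ in a tile $T$ of $\cG_n$, then $|T_i|\asymp|T|/\min(i,N+1-i)^2$.
\item[(B3)] A uniformly quasiconformal homeomorphism of $\CC$ coincides with $\Phi$ on all closed radial rays which end at exposed points.
\end{itemize}
\end{thm}

In the sources, the map in (B3) is the Riemann map on the whole exterior of the pseudo-Siegel disk. That disk is obtained by adding to $Z$ half-disks in $\HH$, based on the parts of tiles of $\cG_n$ at angular distance greater than $2\ell_{n+1}$ from the vertices. Our rays miss these half-disks.

We call $\min(i,N+1-i)$ the {\it rank} of $T_i$. We also need a grid criterion, \cite[Lemma 2.6]{BT}; compare \cite[I, \S4]{dFdM}.
\begin{itemize}
\item[(B4)] Let $\rho$ be a circle homeomorphism. If the partitions $\rho(\cG_n)$ have comparable adjacent tiles and satisfy (B2), then $\rho$ is uniformly quasisymmetric.
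\end{itemize}

Let $s_n$ be the piecewise linear function on $\RR$ whose value at a vertex of $\cG_n$ is the total length of the two adjacent tiles. It is uniformly Lipschitz, and $s_n\asymp|T|$ on each tile $T$. By (B2),
\begin{equation}\label{eq:scales}
s_{n+i}\le C\lambda^is_n\ \text{ everywhere},\qquad s_{n+1}\asymp s_n\ \text{ at exposed points}.
\end{equation}

\subsection{Admissible maps}
Fix $\delta>0$, and let $\eps$ be small depending on $\delta$. A map $g=P\circ j$ is {\it admissible} if:
\begin{itemize}
\item $j$ is a diffeomorphism of $\CC$, holomorphic in $U_{\delta/2}$ and equal to the identity outside $U_\delta$, with $j(z)=z+O(z^2)$ at $0$ and $\|j-\mathrm{id}\|_{C^1}\le\eps$;
\item a $2$-quasiconformal homeomorphism $h$ of $\CC$ fixes $0$ and $c_1$, conjugates $P$ to $g$ on $\partial Z$, and maps $Z$ onto a Siegel disk of $g$ whose closure lies in $U_{\delta/4}$.
\end{itemize}

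Until the end of \S\ref{sec:qd}, the symbols $Z,\Omega,\Pi,c_i,\cG_n,s_n$ refer to an admissible $g$; the domains $U_\delta$ are unchanged. The map $h$ induces a uniformly quasisymmetric map of $\RR$. So (B1) and \eqref{eq:scales} persist, and (B2) persists in the following form, for an absolute $\gamma>0$.
\begin{itemize}
\item[(B2$'$)] A tile of rank $i$ has relative length at least $i^{-1/\gamma}/C$ in its parent. The tiles of rank at least $i$ have total relative length at most $Ci^{-\gamma}$.
\end{itemize}

\subsection{Inverse branches}
We have $g^{-1}(\overline Z)=\overline Z\cup\overline{Z'}$, where the two closed disks meet only at $c$. Hence $g^{-1}(\Omega)\subset\Omega$, and $g:g^{-1}(\Omega)\to\Omega$ is a covering. Let $T$ be an open arc containing none of $c_1,\dots,c_r$. There is a continuous branch $F_{r,T}:\HH\to\HH$ of $g^{-r}$ which takes $T$ to $\RR$, unique up to an integer translation. Let $V_\vartheta(T)\subset\HH$ be the set of points from which $T$ is seen at an angle greater than $\vartheta$.

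\begin{lem}\label{lem:branch}
Let $n\ge n_0(\delta,\vartheta)$ and $r\le q_{n+1}$, and let $T$ have angular length at most $10\ell_n$. Then $F=F_{r,T}$ is conformal in $V_\vartheta(T)$ and maps it into $V_{\vartheta/2}(F(T))$.
\end{lem}

\begin{proof}
Uniformize $\CC\setminus j(\overline Z)$ by $\HH$ as well. A single backward step is a composition $u\circ p$, where $p$ lifts a branch of $P^{-1}:\Omega\to\CC\setminus j(\overline Z)$ and $u$ lifts $j^{-1}$. The map $p$ is holomorphic in all of $\HH$ and reflects across the current arc. By the Schwarz lemma in the slit plane, it does not decrease the angle at which the arc is seen.

The map $u$ is conformal, with bounded distortion, in a strip about $\RR$ whose width depends only on $\delta$. For a short arc $(a,b)$ the function
$$\log\frac{u(w)-u(b)}{w-b}-\log\frac{u(w)-u(a)}{w-a}$$
is real on $\RR$, and its derivative is at most $C(\delta)|b-a|$ near the arc. Its imaginary part is the change of the angle. On $V_{\vartheta/2}((a,b))$ this is at most $C(\delta)|b-a|^2/\vartheta$.

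The backward images of $T$ overlap with bounded multiplicity, and have lengths at most $C\lambda^n$. So the total change of the angle is at most $C(\delta)\lambda^n/\vartheta<\vartheta/2$, and the claim follows by induction on the steps.
\end{proof}

From now on $n_0=n_0(\delta)$ is large. Let $m\ge n_0$, let $r\le q_{m+1}$, and let $T$ have angular radius $2\ell_m$ and center $x$. By Lemma~\ref{lem:branch}, reflection, the Koebe theorem and (B1), the map $F=F_{r,T}$ is conformal with
\begin{equation}\label{eq:koebe}
|F'|\asymp s_m(F(x))/s_m(x)\quad\text{ in the disk }|w-x|<s_m(x)/C.
\end{equation}

For $x\in\partial Z$, let $r_m(x)<q_{m+1}$ be the first time at which its orbit comes within angular distance $3\ell_m$ of $c$. With $r=r_m(x)$, the arc of angular radius $2\ell_m$ about $g^r(x)$ contains none of $c_1,\dots,c_r$. So \eqref{eq:koebe} provides an absolute $\sigma>0$ with the following property.
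\begin{itemize}
\item[(T)] Let $B$ be the hyperbolic unit disk about $x+iy$, where $y\le\sigma s_m(x)$. For $0\le l\le r_m(x)$, the map $g^l$ is conformal in $B$ and changes the ratio $\Im w/s_m(\Re w)$ by a bounded factor. The image $g^l(B)$ lies over the arc of angular radius $2\ell_m$ about $g^l(x)$.
\end{itemize}
In particular, these images overlap with bounded multiplicity. For $n\ge0$ set
$$\Gamma_n=\{x+i\sigma s_n(x)\},\qquad\Delta_n=\{x+iy:0<y<\sigma s_n(x)\}.$$

\subsection{Euclidean geometry at the critical value}
Put $d_n=|c_{1+q_n}-c_1|\asymp|c_{q_n}-c|^2$.

\begin{lem}\label{lem:euclid}
For all $n\ge0$:
\begin{itemize}
\item[(a)] $d_0\asymp1$, $d_{n+1}\asymp d_n$, and $d_{n+i}\le C\lambda^id_n$;
\item[(b)] in the dynamical plane, $\dist(c_1,\Omega\setminus\Delta_n)\ge d_n/C$;
\item[(c)] $g$ maps the half-disk $\{w\in\HH:|w-c|<s_n(c)/C\}$ into $\Delta_n\cup\overline Z$.
\end{itemize}
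\end{lem}

\begin{proof}
By quasiconformal invariance it suffices to prove (a) and (b) for $g=P$, with a smaller $\sigma$. Part (a) follows from (B3) and \eqref{eq:scales}. These also give $|c_{1-q_n}-c_1|\asymp d_n$.

(b) Let $\rho=P^{q_n}|_{\overline Z}$. For every $m$, the vertex sets of $\cG_m$ and $\rho(\cG_m)$ are within angular distance $\ell_{m+1}$ of each other. For $m<n$ this holds because $\rho$ moves points by $\ell_n$. For $m\ge n$ the indices of the two sets can be matched so as to differ by $0$ or $q_{m+1}$. So a tile of $\rho(\cG_{m+1})$ has the same rank, up to a bounded factor, as the tiles of $\cG_{m+1}$ which it meets. By (B1) and (B4), $\rho$ is uniformly quasisymmetric on $\RR$. Since $\rho$ is conformal in $Z$ and a quasicircle is removable, $\rho$ extends to a uniformly quasiconformal map of $\CC$.

An arc of angular length at least $2\ell_n$ overlaps its $\rho$-image and is comparable to it. Hence $\rho$ moves the points of $\Omega\setminus\Delta_n$ a bounded hyperbolic distance. Suppose such a point $z$ has $|z-c_1|=\epsilon d_n$ with $\epsilon$ small. Then
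$$|\rho(z)-z|\le C\dist(z,\partial Z)\le C\epsilon d_n.$$
Quasisymmetry for the triple $z,c_1,c_{1-q_n}$ gives $|\rho(z)-\rho(c_1)|=o(d_n)$ as $\epsilon\to0$. So $d_n=|\rho(c_1)-c_1|=o(d_n)$, which is absurd.

(c) Let $m=n+i$. For the polynomial, join the vertical segments over $c_{q_m}$ and $c_{q_{m+1}}$ by a horizontal segment at height $s_m(c)$. By (B3) and the Koebe theorem, this crosscut lies within Euclidean distance $C\sqrt{d_m}$ of $c$. Its image under $h$ has the same property for $g$, and separates the half-disk $|w-c|<s_m(c)/C$ from infinity. The set $g^{-1}(\Omega\setminus\Delta_n)$ is connected and unbounded, and by (b) it stays at distance at least $\sqrt{d_n}/C$ from $c$. For a large absolute $i$ it misses the crosscut, and hence the half-disk.
\end{proof}

\section{Loss of mass for quadratic differentials}\label{sec:qd}

Let $g$ be admissible. Let $Y$ be a holomorphic vector field in $U_{\delta/2}$ with $Y=O(z^2)$ at $0$. The perturbation $\dot g=g'Y$ moves the critical orbit with the velocity $X$ given by
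\begin{equation}\label{eq:X}
X(0)=X(c_1)=0,\qquad X(c_{i+1})=g'(c_i)\bigl(X(c_i)+Y(c_i)\bigr),\quad i\ge1.
\end{equation}
Let $\varphi$ be an integrable rational quadratic differential whose finite poles lie in $\{0,c_1,c_2,\dots\}$, and put $\langle\varphi,X\rangle=\sum_pX(p)\Res_p\varphi$. The principal estimate of the paper is the following.

\begin{prop}\label{prop:main}
There is an absolute $\nu>0$ such that, if $\eps$ is small depending on $\delta$,
$$|\langle\varphi,X\rangle|\le C(\delta)\sup|Y|\sum_{n\ge0}e^{-\nu n}\int_{\Omega\setminus\Delta_n}|\varphi|.$$
\end{prop}

\subsection{The adjoint equation}
For a quadratic differential $q$ define
$$(j_*q)\circ j=\frac{q}{j_z^2}\cdot\frac{|j_z|^2}{\operatorname{Jac}j},\qquad g_*=P_*j_*.$$
This is the usual push-forward where $j$ is holomorphic, and $j_*$ preserves mass.

Choose numbers $b_i$, $i\ge1$, vanishing for large $i$, so that $b_{i+1}-b_i/g'(c_i)=\Res_{c_{i+1}}\varphi$. Let
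$$q=\Bigl(\sum_{i\ge1}\frac{b_i}{z-c_i}+\frac{b'}z+\frac{b''}{z^2}\Bigr)dz^2,$$
where $b',b''$ are chosen so that $q=O(z^{-3})$ at infinity. Then $q$ is holomorphic and integrable in $\Omega$. Let $M$ be the supremum of $|q|$ outside $U_{\delta/3}$. By \eqref{eq:X}, and since $qY$ has no pole at $0$,
\begin{equation}\label{eq:pairing}
|\langle\varphi,X\rangle|=\Bigl|\sum b_iY(c_i)\Bigr|=\frac1{2\pi}\Bigl|\oint_{\partial U_{\delta/3}}qY\Bigr|\le C(\delta)M\sup|Y|.
\end{equation}

\begin{lem}\label{lem:error}
$\int_\CC|q-g_*q-\varphi|\le C(\delta)\eps M$.
\end{lem}

\begin{proof}
Here $O(\cdot)$ depends on $\delta$. Let $\tilde q$ be the rational function which vanishes at infinity and has the same principal parts as $j_*q$. Outside $j(\overline{U_{\delta/3}})$,
$$\tilde q(z)=\frac1{2\pi i}\oint_{\partial U_{\delta/3}}\frac{q(s)\,ds}{j'(s)(z-j(s))}.$$
So $\tilde q-q$ and $j_*q-q$ are $O(\eps M)$ outside $U_{2\delta/5}$. By the maximum principle, $\tilde q-j_*q=O(\eps M)$ everywhere.

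The rational function $e=q-P_*\tilde q-\varphi$ vanishes at infinity. It has no pole at $c_i$ for $i\ge2$, by the choice of the $b_i$. The leading coefficient of a double pole is a conformal invariant, so the double pole at $0$ cancels. Thus $e=e_0/z+e_1/(z-c_1)$. At infinity $e-P_*(q-\tilde q)=q-P_*q-\varphi=O(z^{-3})$. Comparing two Laurent coefficients gives $e_0,e_1=O(\eps M)$.

Hence $q-g_*q-\varphi=e+P_*(\tilde q-j_*q)$ has mass $O(\eps M)$ in a large disk, and is $O(\eps M)$ on its boundary. Outside the disk it is holomorphic and $O(z^{-3})$, so its mass there is $O(\eps M)$ too.
\end{proof}

\subsection{The loss}
Define the nonnegative density
$$L=g_*|q|+|q-g_*q|-|q|.$$
It measures the cancellation in the sum which expresses $q(z)$ through the two preimages of $z$ and the source $q-g_*q$. Since $g^{-1}(\Omega)\subset\Omega$, for measurable $W\subset\Omega$ we have
\begin{equation}\label{eq:flux}
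\int_{\Omega\setminus W}L\le\int_{\Omega\setminus W}|q-g_*q|+\int_{W\cap g^{-1}(\Omega\setminus W)}|q|.
\end{equation}

Let $F$ be a branch of $g^{-r}$ on a disk $B\subset\Omega$, and let $\tilde F$ be the branch which differs from it only in the last step. Write $F^*q$ for the push-forward of $q$ from $F(B)$ to $B$. Expand $q$ and $|q|$ step by step along $F$, and apply the triangle inequality to all terms but two. This gives
\begin{equation}\label{eq:align}
\int_B\Bigl(|F^*q|+|\tilde F^*q|+|q-F^*q-\tilde F^*q|-|q|\Bigr)\le\sum_{l=1}^{r}\int_{g^l(F(B))}L.
\end{equation}
In particular, the mass of $F(B)$ exceeds that of $B$ by at most the right-hand side.

Put $Q=\Pi^*q$ and $\|Q\|(w)=(\Im w)^2|Q(w)|$. Let $w_n=c+is_n(c)\in\HH$, and let $B_n$ be the hyperbolic disk of radius $R_0$ about $w_n$. Define
$$M_n=\int_{B_n}|Q|,\qquad L_n=\int_{\{R_0^{-1}\le\Im w/s_n(\Re w)\le R_0\}}L,$$
where the second integral is over one period. The absolute constant $R_0$ is large compared with $1/\sigma$ and the constants in \eqref{eq:koebe} and (T). The bands which define the $L_n$ overlap with bounded multiplicity, by \eqref{eq:scales}.

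By (T), the unit disk about a point of $\Gamma_m$ travels inside the $m$-th band until it lands in $B_m$. So \eqref{eq:align} and the mean value inequality give
\begin{equation}\label{eq:spread}
\sup_{\Gamma_m}\|Q\|\le C(M_m+L_m),\qquad m\ge n_0.
\end{equation}

\subsection{A maximum principle}
If $\theta$ has large partial quotients, then $\Gamma_m$ comes extremely close to $\RR$ in places. The next lemma shows that this does no harm.

\begin{lem}\label{lem:max}
Let $w$ be within hyperbolic distance $R$ of $w_n$, and let $m-n$ be large depending on $R$. Then $w$ lies above $\Gamma_m$, and for the harmonic measure $\omega$ of $\Gamma_m$ at $w$,
$$\log\|Q\|(w)\le\int\log\|Q\|\,d\omega+C(R)(m-n).$$
The part of $\Gamma_m$ over an arc of angular length $\ell_n$ ending at $c$ has measure at least $1/C(R)$. The part over a tile of $\cG_m$ has measure at most $C(R)\lambda^{m-n}$.
\end{lem}

\begin{proof}
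By \eqref{eq:scales}, the disk of radius $R+1$ about $w_n$ lies above $\Gamma_m$. The function $\log|Q|$ is subharmonic and bounded from above in the domain above $\Gamma_m$. So the inequality reduces to
\begin{equation}\label{eq:entropy}
\int\log^+\frac{s_n(c)}{s_m(x)}\,d\omega(x)\le C(R)(m-n),
\end{equation}
where $\Gamma_m$ is parametrized by $x\in\RR$. By the Harnack inequality we may take $w=w_n$ in all the claims about $\omega$.

The curve $\Gamma_m$ is a uniformly Lipschitz graph. So the Riemann map from the domain above it to $\HH$, chosen to commute with $w\mapsto w+1$, defines a uniformly quasisymmetric coordinate $u=u(x)$. Let $T_l$ be the union of the two tiles of $\cG_l$ adjacent to $c$. Then
$$d\omega\asymp\frac{|u(T_n)|\,du}{(|u-u(c)|+|u(T_n)|)^2}.$$
Properties (B1), (B2$'$) and \eqref{eq:scales} hold in the coordinate $u$ as well. This gives the last two claims. It also shows that $d\omega\le C\lambda^{n-l}du/|u(T_l)|$ on $T_l\setminus T_{l+1}$ for $l<n$, and on $T_n$ for $l=n$.

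Use (B2$'$) in both coordinates. The $u$-average, over any tile, of the logarithm of the ratio of its length to the length of its child is bounded. Summing over generations, the $u$-average of $\log^+(|T|/s_m)$ over a tile $T$ of $\cG_l$ is at most $C(m-l)$. So $T_{-1}$ contributes at most $C\sum_{l\le n}\lambda^{n-l}(m-l)\le C(m-n)$ to \eqref{eq:entropy}. The period at distance $p\ge1$ from $c$ contributes at most $C\lambda^n(m+1)/p^2$.
\end{proof}

\subsection{A definite loss on every scale}

\begin{lem}\label{lem:loss}
There are absolute $N$ and $C$ such that, after increasing $n_0(\delta)$,
$$M_n\le\sum_{i=1}^N4^{-i}M_{n+i}+C\sum_{i=0}^NL_{n+i},\qquad n\ge n_0.$$
\end{lem}

\begin{proof}
Suppose not. Then there is a sequence of data $(\delta,g,q,n)$, normalized by $M_n=1$, along which $L_{n+i}\to0$ and eventually $M_{n+i}\le4^i$, for each fixed $i\ge0$. We can take $n$ so large that Lemma~\ref{lem:branch} applies with $\vartheta\to0$. Rescale $\HH$ by $w\mapsto(w-c)/s_n(c)$. By \eqref{eq:spread} and Lemma~\ref{lem:max}, a subsequence of the differentials $Q$ converges locally uniformly to some $Q_\infty\not\equiv0$.

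\smallskip\noindent{\it Step 1: the return maps multiply $Q_\infty$ by constants.}
Let $T\ni c$ be the open arc with endpoints $c_{q_n}$ and $c_{q_{n+1}}$. The first return map to $T$ consists of $g^{q_n}$ and $g^{q_{n+1}}$. Let $r$ be either return time, and let $\tilde T$ be the open arc of angular length $\ell_n$ adjacent to $T$ at $c_r$. The points $c_1,\dots,c_{q_{n+1}}$ are $\ell_n$-separated, so none lies in $T\cup\tilde T$.

The branches $F=F_{r,T}$ and $\tilde F=F_{r,\tilde T}$ agree in the first $r-1$ steps. They differ in the last one. Indeed, a branch of $g^{-1}$ which sent both sides of $c_1$ to $\partial Z$ would cover a half-neighborhood of $c$, and such a half-neighborhood meets $Z'$.

By Lemma~\ref{lem:branch} and reflection, the rescaled $F$ and $\tilde F$ converge along a subsequence to holomorphic maps of $\HH$, which extend across the limiting arcs. The limits are not constant. Indeed, the points at angular distance between $\ell_{n+4}$ and $2\ell_{n+4}$ from $c_r$ form an arc in $T$ and an arc in $\tilde T$. By (B1) and \eqref{eq:scales}, each has definite length, lies well inside, and is mapped to an arc of definite length near $c$.

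Apply \eqref{eq:align} to the unit disk $B$ about $c_r+i\sigma s_{n+2}(c_r)$. By \eqref{eq:koebe} the right-hand side is at most $CL_{n+2}$, which tends to $0$. So in the limit
$$|F^*Q_\infty|+|\tilde F^*Q_\infty|+|Q_\infty-F^*Q_\infty-\tilde F^*Q_\infty|=|Q_\infty|$$
on a disk. The meromorphic functions $F^*Q_\infty/Q_\infty$ and $\tilde F^*Q_\infty/Q_\infty$ are therefore real, and hence constant. They are positive and their sum is at most $1$. Thus there is $b<1$ such that, for both return times, the limit branch satisfies
\begin{equation}\label{eq:b}
|F^*Q_\infty|\le b\,|Q_\infty|\quad\text{ in all of }\HH.
\end{equation}

\smallskip\noindent{\it Step 2: $Q_\infty$ vanishes.}
Fix a large $i$ and put $m=n+i$. Call $x\in T$ {\it good} if its orbit returns to $T$ at least $i^2$ times up to the time $r_m(x)$. The first return map is a rotation of $T$ with its ends identified. So the other points of $T$ lie in at most $2i^2$ arcs of angular length at most $6\ell_m$. By Lemma~\ref{lem:max}, the part of $\Gamma_m$ over good points has harmonic measure at least $1/C$ at each $w\in B_n$.

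Let $B$ be the unit disk about a point of $\Gamma_m$ over a good $x$; we ignore the countably many $x$ in the full orbit of $c$. On its way to $B_m$, the disk $B$ passes through $\mathbf F(B_m)$, where $\mathbf F$ is a composition of $i^2$ of the branches in \eqref{eq:b}. For fixed $i$ there are finitely many such compositions, and the rescaled $B_m$ stays in a compact subset of $\HH$. So $\mathbf F(B_m)$ has mass at most $b^{i^2}4^i+o(1)$. Applying \eqref{eq:align} to the earlier part of the orbit of $B$, we obtain
$$\|Q\|\le Cb^{i^2}4^i+o(1)$$
on the good part of $\Gamma_m$. On the rest, $\|Q\|\le C4^i$ by \eqref{eq:spread}. Lemma~\ref{lem:max} now gives
$$\log\|Q_\infty\|\le Ci+\frac{i^2}{C}\log b$$
on the rescaled $B_n$. Letting $i\to\infty$, we get $Q_\infty\equiv0$, a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}
For $n\ge n_0$ let $W_n$ consist of the points $g^l(x+iy)$ with $x+iy\in\Delta_n$ and $0\le l\le r_n(x)$. By (T),
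$$\Delta_n\subset W_n\subset\{\Im w\le Cs_n(\Re w)\}.$$
A point can leave $W_n$ only from the box of height $Cs_n(c)$ over the arc of angular radius $5\ell_n$ about $c$.

We claim that, for a small absolute $\sigma'$, the points of this box with $\Im w\le\sigma's_n(c)$ are mapped into $\Delta_n\cup\overline Z$. Over the arc of angular radius $\ell_{n+i}$ about $c$, with $i$ large and absolute, this is Lemma~\ref{lem:euclid}(c). Each of the two remaining arcs is mapped well inside an arc $T$ of angular length $6\ell_n$ ending at $c_1$, by (B1) and \eqref{eq:scales}. There the claim follows from the Koebe theorem for $F_{1,T}$.

So $W_n\cap g^{-1}(\Omega\setminus W_n)$ lies within a bounded hyperbolic distance of $w_n$. Combine \eqref{eq:flux}, Lemma~\ref{lem:max} and \eqref{eq:spread}. For a large absolute $N$ and all $n\ge n_0$, we get
\begin{equation}\label{eq:hole}
\sum_{m=n_0}^{n-N}L_m\le C\int_{\Omega\setminus\Delta_n}|q-g_*q|+C(M_{n+N}+L_{n+N}).
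\end{equation}

Let $\nu<1/N$ be small, and put $S=\sum_{n\ge n_0}e^{-\nu n}L_n$. The sequences $M_n$ and $L_n$ are bounded, since $q$ is integrable in $\Omega$. So Lemma~\ref{lem:loss} gives $\sum_{n\ge n_0}e^{-\nu n}M_n\le CS$. Multiply \eqref{eq:hole} by $e^{-\nu n}$ and sum over $n$:
$$\frac S\nu\le C\sum_{n\ge n_0}e^{-\nu n}\int_{\Omega\setminus\Delta_n}|q-g_*q|+CS.$$
Fix an absolute $\nu$ for which the last term is absorbed on the left.

The Green function of $\overline Z$ is at least $\delta/12$ on $\partial U_{\delta/3}$, because $\overline Z\subset U_{\delta/4}$. So Lemma~\ref{lem:max} with $n=0$, together with \eqref{eq:spread}, gives $M\le C(\delta)(M_m+L_m)\le C(\delta)S$ for some $m=m(\delta)$. By Lemma~\ref{lem:error},
$$M\le C(\delta)\sum_{n\ge0}e^{-\nu n}\int_{\Omega\setminus\Delta_n}|\varphi|+C(\delta)\eps M.$$
For small $\eps$ the last term is absorbed, and \eqref{eq:pairing} completes the proof.\qed

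\section{Universality for all rotation numbers}\label{sec:univ}

To integrate Proposition~\ref{prop:main} we use a theorem of Zhang \cite{Zh}. It states that a Siegel disk of bounded type $\theta$ of a rational map of degree $d$ is a $K(d,\theta)$-quasidisk with a critical point on its boundary.

\begin{proof}[Proof of Theorem~\ref{thm:univ}]
In this proof $C$ may depend on $\delta$.

\smallskip\noindent{\it Step 1: polynomial perturbations.}
Let $\theta$ be noble. Let $f$ be a polynomial with $f=O(z^2)$ at $0$ and $|f|\le\eps$ in $U_{2\delta}$. Consider the polynomials
$$g_t=P\circ(\mathrm{id}+tf),\qquad|t|<2.$$
Each has exactly one critical point $c(t)$ in $U_\delta$, and its critical value is $c_1$. Let $Z_t$ be the Siegel disk of $g_t$ at $0$.

The closed disk $\overline{Z_t}$ depends continuously on $t$. Indeed, the $Z_t$ are uniform quasidisks, and by Siegel's theorem they contain a fixed disk about $0$. They are locally uniformly bounded; near $t=0$ this is because $g_t$ is quadratic-like in a large disk. So any limit as $t\to t_0$ is a quasidisk which $g_{t_0}$ maps conformally onto itself. It has a critical point on its boundary, and therefore equals $Z_{t_0}$.

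Hence the set of $t$ with $\overline{Z_t}\subset U_{\delta/4}$ is open. On this set $c(t)\in\partial Z_t$, so the orbit $c_i(t)$ is dense in $\partial Z_t$ and moves holomorphically. By the $\lambda$-lemma, disks with nearby parameters are related by quasiconformal maps with dilatation close to $1$, which conjugate the boundary dynamics.

Multiply $f$ by a smooth cutoff which equals $1$ in $U_{\delta/2}$ and vanishes outside $U_\delta$. By the Koebe theorem its gradient can be bounded in terms of $\delta$ alone. Suppose that the resulting maps are admissible for $0\le t<t_*$, where $t_*\le1$. The velocity $X=\dot c_i$ satisfies \eqref{eq:X} with $Y=f/(1+tf')$. So Proposition~\ref{prop:main} gives
$$|\langle\varphi,X\rangle|\le C\eps\int_\CC|\varphi|.$$
Thus every finite configuration $\{0,\infty,c_1(t),\dots,c_N(t)\}$ moves with Teichm\"uller speed at most $C\eps$. Letting $N\to\infty$, we obtain $e^{C\eps}$-quasiconformal maps $h_t$ which fix $0$ and $c_1$ and satisfy $h_t(c_i)=c_i(t)$.

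These maps are close to the identity on bounded sets, and $U_{\delta/8}$ contains a Euclidean neighborhood of $\overline Z$ whose size depends only on $\delta$. So $\overline{Z_t}=h_t(\overline Z)\subset U_{\delta/8}$. The same bounds hold at $t_*$ by continuity. By the previous paragraph, admissibility persists beyond $t_*$; it also holds near $t=0$. It therefore holds on $[0,1]$, and we put $h=h_1$. None of the constants depends on the degree of $f$.

\smallskip\noindent{\it Step 2: conformality.}
Let $z_N=c_{1+q_N}$, and let $z$ be a point of the critical orbit with $|z-c_1|\le Cd_N$. The ratio $\varrho(t)=(z(t)-c_1)/(z_N(t)-c_1)$ is bounded. Its derivative is $\langle\varphi,X\rangle$, where
$$\varphi=\frac1{z_N-c_1}\Bigl(\frac1{s-z}-\frac{\varrho}{s-z_N}-\frac{1-\varrho}{s-c_1}\Bigr)ds^2$$
and all points are taken at time $t$. The mass of $\varphi$ outside the disk of radius $R$ about $c_1$ is at most $C\min(1,d_N/R)$. By Lemma~\ref{lem:euclid},
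$$\int_{\Omega\setminus\Delta_n}|\varphi|\le C\min(1,\lambda^{N-n}).$$
So Proposition~\ref{prop:main} gives $|\varrho(1)-\varrho(0)|\le C\eps\lambda^N$, with a new absolute $\lambda<1$.

Put $\kappa_N=(h(z_N)-c_1)/(z_N-c_1)$. Taking $z=z_{N+1}$ gives $\kappa_{N+1}/\kappa_N=1+O(\eps\lambda^N)$. So $\kappa_N$ converges at this rate to some $\kappa_\infty=1+O(\eps)$. For general $z$ choose $N$ with $|z-c_1|\asymp d_N$. By Lemma~\ref{lem:euclid}(a), $\lambda^N\le Cd_N^\alpha$ for an absolute $\alpha\in(0,1)$. Hence on $\partial Z$
$$h(z)-c_1=\kappa_\infty(z-c_1)\bigl(1+O(\eps|z-c_1|^\alpha)\bigr).$$
With $j=\mathrm{id}+f$ we have $(j(h(z))-c)^2=h(P(z))-c_1$. Extract the square root on the connected set $\partial Z\setminus\{c\}$ and apply $j^{-1}$. This gives the required estimate at $c$.

\smallskip\noindent{\it Step 3: the general case.}
Let $\theta$ and $g$ be as in the theorem. After a linear conjugacy $C\eps$-close to the identity, the critical value of $g$ is $c_1$. By Rouch\'e's theorem, the only zero of $g-c_1$ in $U_{\delta/2}$ is the double zero at $c(g)$. So $j=c+\sqrt{g-c_1}$ is holomorphic there, and for a suitable sign
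$$g=P\circ j,\qquad|j-\mathrm{id}|\le C\eps,\qquad j(z)=z+O(z^2).$$

By Runge's theorem, choose polynomials $f_i=O(z^2)$ converging to $j-\mathrm{id}$ locally uniformly in $U_{\delta/2}$. Choose noble numbers $\theta_i\to\theta$. For large $i$ we have $\overline{Z_{\theta_i}}\subset U_{\delta/8}(\theta)$, and hence $U_{\delta/4}(\theta_i)\subset U_{3\delta/8}(\theta)$. Apply Steps 1 and 2 to $P_{\theta_i}\circ(\mathrm{id}+f_i)$, with $\delta/8$ in place of $\delta$. The constants are uniform, so any limit of the conjugacies has the stated properties.
\end{proof}

Lemma~\ref{lem:euclid}(a) also passes to the limit. So for every irrational $\theta$,
\begin{equation}\label{eq:allscales}
|c_{q_{n+1}}-c|\asymp|c_{q_n}-c|,\qquad|c_{q_{n+i}}-c|\le C\lambda^i|c_{q_n}-c|.
\end{equation}
Corollary~\ref{cor:scaling} follows.

\section{Hyperbolicity of the horseshoe}\label{sec:hyp}

Constants may now depend on $A$, $\cB$ and $k$, and renormalization times are multiples of $k$. Fix an absolute $\lambda<1$ such that $|c_{q_{n+i}}-c|^\alpha\le C\lambda^i|c_{q_n}-c|^\alpha$, with $\alpha<1$ from Theorem~\ref{thm:univ}. We say that a tangent vector $v$ {\it decays} if $\|D\cR^nv\|=O(\lambda^n)$.

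We write a tangent vector at $(\eta,\xi)$ as a pair of vector fields
$$v=(Y_\eta,Y_\xi)=(\dot\eta/\eta',\ \dot\xi/\xi').$$
They have at most simple poles at $0$. A change of coordinate along a vector field $X$ produces $\partial X=(\eta^*X-X,\ \xi^*X-X)$. Rescaling adds such a term with $X$ affine.

\subsection{The commutator}
At a commuting pair, the variation of the commutator is measured by the germ
$$\kappa(v)=Y_\xi+\xi^*Y_\eta-Y_\eta-\eta^*Y_\xi=O(z^2).$$
Let $\|\kappa\|$ be its supremum on a small fixed disk about $0$. We call $v$ {\it commuting} if $\kappa(v)=0$. Passing to $(\eta^a\circ\xi,\eta)$ only changes the sign of $\kappa$. Rescaling by $\mu$ replaces it with $\kappa(\mu z)/\mu$. So by \eqref{eq:allscales}, on any fixed disk and for large $n$,
\begin{equation}\label{eq:kappa}
|\kappa(D\cR^nv)|\le C\lambda^n\|\kappa(v)\|.
\end{equation}

\begin{lem}\label{lem:correct}
There are $m$ and $C$ with the following property. Let $v$ be a tangent vector at $\zeta_n^\theta$, with $n$ large. If $\kappa(v)$ extends to the $r$-neighborhood of $I$ and is bounded there by $\epsilon$, then $D\cR^mv$ is within $C\epsilon$ of a commuting vector.
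\end{lem}

\begin{proof}
Work in the plane of $P$. The map $P^{q_n}$ takes the end $c_1$ of the arc $P(I)$ conformally to the other end, and glues a neighborhood of this arc into an annulus. Solving the Cousin problem on the annulus, we find a holomorphic vector field $X$ near $P(I)$ with
$$(P^{q_n})^*X-X=(P^{q_n-1})^*\kappa(v)\quad\text{ near }c_1.$$
Then $v'=(P^*X-\kappa(v),\,0)$ has $\kappa(v')=\kappa(v)$. It satisfies the linearized normalizations, because $\eta'\cdot P^*X$ is even about $c$. After rescaling, these Cousin problems form a precompact family. So $v'$ can be chosen of size at most $C\epsilon$ in neighborhoods of the arcs of a definite size. By (H3), $\|D\cR^mv'\|\le C\epsilon$ for a fixed $m$.
\end{proof}

\subsection{The unstable direction}

\begin{prop}\label{prop:tau}
There is a continuous family of nonzero linear functionals $\tau$ on $T_\zeta\cB$, $\zeta\in\Lambda_A$, such that $\tau(D\cR^kv)=b^{-2}\tau(v)$, where $b=b(\zeta)=\prod_{i<k}\beta(\cR^i\zeta)\le1/2$.
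\end{prop}

\begin{proof}
Write the vector fields in the coordinate $t$, and let $\beta=\beta(\zeta)$. For a small $t_0$ in the half-plane put
$$\tau_{t_0}(v)=\int_{t_0}^{t_0+1}Y_\eta\,dt-\int_{t_0}^{t_0-\beta}Y_\xi\,dt.$$
This functional vanishes on the vectors $\partial X$, and its derivative in $t_0$ is $\kappa(v)(t_0)$.

The maps $\eta^a\circ\xi$ and $\eta$ are translations by $1-a\beta$ and $-\beta$. Their variations are $Y_\xi(t)+\sum_{i<a}Y_\eta(t+1-i\beta)$ and $Y_\eta(t)$. So the corresponding expression for the new pair is
$$\int_{t_0}^{t_0-\beta}Y_\xi\,dt-\int_{t_0+1-a\beta}^{t_0+1}Y_\eta\,dt-\int_{t_0}^{t_0+1-a\beta}Y_\eta\,dt=-\tau_{t_0}(v).$$
After $k$ steps the coordinate $t$ is divided by $b$. Therefore, for a fixed $t_0$,
$$\tau_{t_0}(D\cR^kv)=b^{-2}\tau_{bt_0}(v)=b^{-2}\tau_{t_0}(v)+O(\|\kappa(v)\|).$$
By \eqref{eq:kappa}, the limit
$$\tau(v)=\lim_{n\to\infty}\tau_{t_0}(D\cR^nv)\prod_{i<n}\beta(\cR^i\zeta)^2$$
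exists uniformly. It has the required invariance, and $|\tau(v)-\tau_{t_0}(v)|\le C\|\kappa(v)\|$.

If $\dot\xi=0$, then $\|\kappa(v)\|$ involves only the values of $\dot\eta$ near $0$ and $1$, whereas $\tau_{t_0}(v)$ is an integral along an arc joining these two neighborhoods. By Mergelyan's theorem there is a polynomial $\dot\eta$, vanishing to third order at $0$ and $1$, with $\tau_{t_0}(v)=1$ and $\|\kappa(v)\|$ arbitrarily small. So $\tau\ne0$.
\end{proof}

\subsection{Perturbations of the polynomial}

\begin{lem}\label{lem:dense}
Let $E$ be a two-dimensional space of commuting vectors at $\zeta^\theta_n$, with $n$ large. Then, for some $m$, the map $D\cR^m|_E$ is a limit of linear maps, each of which takes some nonzero vector of $E$ to a decaying vector.
\end{lem}

\begin{proof}
Work in the plane of $P$. Let $Y$ be a vector field holomorphic near $\partial Z$, except for at most a simple pole at $c$. The perturbation $\dot P=P'Y$ gives the pair
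$$[Y]=\Bigl(\sum_{i<q_{n+1}}(P^i)^*Y,\ \sum_{i<q_n}(P^i)^*Y\Bigr).$$
It becomes a tangent vector after an affine normalization, and $[P^*X-X]=\partial X$.

\smallskip\noindent{\it Step 1: every commuting $v$ has the form $[Y]-\partial X$, with $X$ holomorphic near $I\cup J$.}
The points $c_i$, $0\le i<q_n+q_{n+1}$, cut $\partial Z$ into the arcs $P^i(I)$, $i<q_{n+1}$, and $P^i(J)$, $i<q_n$. Let $Y^0$ equal $Y_\eta$ on $I$, equal $Y_\xi$ on $J$, and vanish on the other arcs. Its jump at $c_i$, that is, the difference of the two germs there, is denoted $y_i$. The nonzero jumps are
$$y_0=Y_\eta-Y_\xi,\qquad y_{q_n}=-Y_\eta,\qquad y_{q_{n+1}}=Y_\xi.$$

Solve a Cousin problem in a neighborhood of $\partial Z$ to get a piecewise holomorphic $X$ with no jump at $c_0$, and with the jump $\sum_{l\ge i}(P^{l-i})^*y_l$ at $c_i$ for $i\ge1$. Then $Y=Y^0+P^*X-X$ has no jump at $c_i$ for $i\ge1$. Its jump at $c_0$ is $\sum_l(P^l)^*y_l=-\kappa(v)=0$. The restriction of $X$ to $I\cup J$ extends holomorphically to a neighborhood of this arc, and $[Y]=v+\partial X$.

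\smallskip\noindent{\it Step 2: approximation.}
By Runge's theorem, $Y$ is a limit, near $\partial Z$, of rational fields whose finite poles are at $0$ and $c$, the latter simple. By (H3) the corresponding tangent vectors converge in norm after $m$ renormalizations, where $m$ depends only on the neighborhood.

For $l\ge0$, the field $P^*z^{-l}-z^{-l}$ starts at $0$ with the nonzero term $(e^{-2\pi i(l+1)\theta}-1)z^{-l}$. Its only other pole in $\overline Z$ is a simple one at $c$. Also, $P^*z-z=-z^2/P'(z)$ has a simple pole at $c$. So each of our rational fields has the form
$$(P^*X_1-X_1)+\gamma z+Y_1,$$
where $X_1$ is a Laurent polynomial, and $Y_1=O(z^2)$ is holomorphic near $\overline Z$. Do this for a basis of $E$. Some nontrivial combination of the two approximations has $\gamma=0$. It remains to show that the vectors $\partial X$ and $[Y_1]$ decay.

\smallskip\noindent{\it Step 3: decay.}
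The vectors $\partial X$ decay, since rescaling by $\mu$ makes the non-affine part of $X$ of size $O(\mu)$.

For $[Y_1]$, apply Theorem~\ref{thm:univ} to $P\circ(\mathrm{id}+tY_1)$ with $t$ in a small disk. The rescaled positions of the postcritical points in the arcs of level $l$ are holomorphic in $t$, and vary by $O(\lambda^l)$. By the Cauchy estimate, their velocity $X_l$ at $t=0$ is $O(\lambda^l)$. The tangent vector $v_l$ of level $l$ has $\dot\eta=X_l\circ\eta-\eta'X_l$ on a dense subset of $I$, and likewise for $\dot\xi$. So $v_l=O(\lambda^l)$ on the arcs.

The vector $v_{l+k}$ depends only on the values of $v_l$ in compact parts of the domains. By the two-constants theorem, $\|v_{l+k}\|\le\frac12\lambda^k\|v_l\|+C\lambda^l$. Hence $\|v_l\|=O(\lambda^l)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hyp}}
We claim that every ergodic measure of $\cR^k$ on $\Lambda_A$ has at most one Lyapunov exponent greater than $\log\lambda$. Exponents are counted with complex multiplicity, and per step of $\cR$.

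Suppose not. Apply the multiplicative ergodic theorem for compact operators \cite{GTQ} at a typical $\zeta$. Along its orbit there is an invariant splitting $F_n\oplus S_n$, where $F_n$ carries the exponents greater than $\log\lambda$ and $2\le\dim F_n<\infty$. There are also Lyapunov norms, which differ from the given norm by subexponential factors, and numbers $\chi>\chi'>\log\lambda$. In these norms $D\cR^k$ expands $F_n$ by at least $e^{k\chi}$, and $S_n$ by at most $e^{k\chi'}$.

Take $\theta$ from (H2). In local charts of $\cB$, the derivatives of $\cR^k$ at $\zeta_n^\theta$ and at $\cR^n\zeta$ are exponentially close. So for $n\ge n_1$ the derivative along $\zeta_n^\theta$ strictly preserves the cones
$$K_n=\{f+s:|s|\le|f|\},\qquad K_n'=\{f+s:|s|\le|f|/2\},$$
where $f\in F_n$ and $s\in S_n$. It expands the $F_n$-component of a vector in $K_n$ by at least $e^{k\chi'}$. In particular, no nonzero vector of $K_n$ decays.

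Iterate a plane in $F_{n_1}$ along $\zeta_n^\theta$. It stays in $K'_n$, and by \eqref{eq:kappa} the commutators of its unit vectors become exponentially small. By Lemma~\ref{lem:correct}, at some later time there is a plane of commuting vectors strictly inside $K_n$. By Lemma~\ref{lem:dense}, at a still later time $K_n$ contains a nonzero decaying vector. This contradiction proves the claim.

Put $E^s=\ker\tau$. By Proposition~\ref{prop:tau}, it is a continuous invariant subbundle of codimension one, and the quotient has a positive exponent. By the claim, all exponents of $E^s$ are at most $\log\lambda$, for every ergodic measure. The semi-uniform subadditive ergodic theorem \cite{SS} gives $\|D\cR^n|_{E^s}\|\le C\lambda^{n/2}$.

Finally, $E^s$ is uniformly contracted, the quotient is uniformly expanded, and the base dynamics is invertible. The graph transform therefore gives a continuous invariant line bundle $E^u$ complementary to $E^s$. On it $\|v\|\asymp|\tau(v)|$, and Proposition~\ref{prop:tau} gives the rate of expansion. The theorem follows, with $\sqrt\lambda$ in place of $\lambda$.\qed

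\end{document}
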